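\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[On the isomorphism problem for subgroups of $F$]{On the isomorphism problem for subgroups of the Thompson group $F$ and of the Brown-Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Several families of subgroups of the Thompson group $F$ have been classified up to isomorphism, and many properties of a subgroup can be computed from its generators. We prove that the isomorphism problem for finitely generated subgroups of $F$ is nevertheless unsolvable, already for subgroups with two generators. More precisely, there are $f,g\in F$ such that no algorithm decides, given $h\in F$, whether $\langle f,h\rangle$ is isomorphic to $\langle f,g\rangle$. The same holds in all the Brown-Thompson groups $F_k$ and in Jones's oriented subgroups $\vec F$ and $\vec F_3$. We also construct a finitely generated subgroup of $F$ in which one cannot decide whether two elements differ by an automorphism.
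\end{abstract}
\maketitle

\section*{Introduction}
A large part of the literature on the Thompson group $F=F_2$, and on the groups $F_k$ of Brown \cite{Brown}, is concerned with identifying their subgroups up to isomorphism. The subgroups of finite index in $F$ were classified by Bleak and Wassink \cite{BW}. Golan and Sapir showed that Jones's oriented subgroup $\vec F\leq F$ is isomorphic to $F_3$ and gives rise to a maximal subgroup of infinite index \cite{GS,GS2}. Aiello and Nagnibeda \cite{AN} obtained a maximal subgroup of $F_3$ from the ternary oriented subgroup $\vec F_3$, and Golan \cite{Go3} recently proved that it is isomorphic to $F_4$. Further maximal subgroups, again isomorphic to Brown-Thompson groups, appear in \cite{Go2,GoS}. These results lead to a general question, which is Dehn's isomorphism problem for this class of groups: is there an algorithm that, given two finite sets of tree diagrams, decides whether they generate isomorphic groups?

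There are reasons to hope for a positive answer. The conjugacy problem and the simultaneous conjugacy problem are solvable in $F$ \cite{GuS,KM}. One can decide whether a finite set generates $F$ \cite{Go1} and whether it generates a solvable group \cite{BBH}. For finitely generated closed subgroups with finitely many orbits on the dyadic rationals, one can decide finite presentability and compute a finite presentation when there is one \cite{Go4}. Moreover, the usual source of unsolvability is missing. Miller's theorem \cite{Mil} on the isomorphism problem for subgroups applies to groups containing a direct product of two non-abelian free groups, whereas $F$ has no non-abelian free subgroup at all \cite{BS}. The negative results about $F$ that we know of concern other questions, such as the conjugacy problem in extensions of $F$ \cite{BMV}, systems of equations \cite{EL}, and membership in submonoids of $\IZ\wr\IZ\leq F$ \cite{LSZ}.

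In this paper we show that the answer is negative. It remains negative if both subgroups are generated by two elements and one of the subgroups is fixed. Two is the least possible number of generators here, since $F$ is torsion-free.

The proof replaces free subgroups by a free monoid of endomorphisms. We construct a subgroup $K\leq F$ and an orbit $V$ of pairwise disjoint intervals, such that the free monoid on two letters acts on $V$ by $K$-equivariant maps. Whether an extension of submodules of $(\IZ V)^n$ splits then depends on linear equations whose unknowns are multiplied by words on both sides, and such equations can simulate a queue. The difficulty is to impose many equations on the same unknowns. We impose each of them in a different quotient of $V$, and we design $K$ so that the relevant words remain distinct in all these quotients. The generators of $K$ are modelled on the geometrically fast sets of Bleak, Brin, Kassabov, Moore and Zaremsky \cite{BBKMZ}, whose ping-pong argument we use. We also use an observation of Post \cite{Post} on deterministic rewriting and, to reduce the number of generators, a wreath product embedding in the tradition of \cite{NN}.

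The paper is organised as follows. Section 1 collects the standard facts that we need. The group $K$ is constructed in Section 2, and the linear equations are studied in Section 3. In Section 4 we turn them into a splitting problem for modules. Section 5 contains the first two main results: the isomorphism problem for finitely generated subgroups of $F$ is unsolvable (Theorem \ref{thm-iso}), and $F$ has a finitely generated subgroup with unsolvable automorphism problem (Theorem \ref{thm-aut}). In Section 6 we pass to two generators (Theorem \ref{thm-two}), deduce the result for $F_k$, $\vec F$ and $\vec F_3$, and state two open problems.

\section{Preliminaries and notation}
Groups act on the left, so the letters of a word are applied from right to left. The derived subgroup of $G$ is denoted by $G'$. If $K$ acts on a set $V$, then $H^{(V)}$ is the group of finitely supported functions $V\to H$, and $H\wr_VK:=H^{(V)}\rtimes K$.

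We call an increasing piecewise linear map \emph{dyadic} if it has finitely many pieces, dyadic rational breakpoints with dyadic rational images, and slopes that are powers of $2$. The group $F$ consists of the dyadic homeomorphisms of $[0,1]$. We refer to \cite{CFP} for its basic properties. Replacing $[0,1]$ by another interval with dyadic endpoints gives an isomorphic group. For each $k$, the group $F$ is transitive on increasing $k$-tuples in $D:=\IZ[1/2]\cap(0,1)$. It is generated by two elements $s_0,s_1$ with $s_0(t)=t/2$ and $s_1(t)=t$ for $t\leq 1/2$. The subgroup $F'$ is non-abelian and simple, and its centralizer in $F$ is trivial.

By taking elements with disjoint supports, some of them inside a fundamental domain of another element, one sees that $F$ contains $(\IZ^n\wr\IZ)\times\IZ^n$ for every $n$. Adding a middle edge to each caret of a tree diagram defines an embedding $\iota\colon F\to F_3$, see \cite[Section 1]{AN}. In the other direction, $F_3\cong\vec F\leq F$ by \cite{GS}.

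Let $\Gamma$ be the free group on $x,y$, and let $\Gamma^+$ be the monoid of positive words, including the empty word. We identify elements of $\Gamma$ with reduced words, and we write $p(\gamma)$ for the coefficient of $\gamma$ in $p\in\IQ\Gamma$. Put
$$
\CB:=\{u^{-1}w\;|\;u,w\in\Gamma^+\}.
$$
A reduced word is in $\CB$ exactly when all its negative letters stand to the left of all its positive letters.

A {\bf queue machine} has a finite set $Q$ of states, an initial state $\sigma_0$, a different halting state, and a finite set of rules
$$
\alpha=(\sigma_\alpha,r_\alpha,u_\alpha,\tau_\alpha)\in Q\times\{x,y\}\times\Gamma^+\times Q .
$$
A rule is determined by the pair $(\sigma_\alpha,r_\alpha)$, and $\sigma_\alpha$ is never the halting state. The rule $\alpha$ transforms configurations in $Q\times\Gamma^+$ by
\begin{equation}\label{eq-step}
(\sigma_\alpha,\mu r_\alpha)\longrightarrow(\tau_\alpha,u_\alpha\mu).
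\end{equation}
The machine \emph{halts on} $w\in\Gamma^+$ if the run starting at $(\sigma_0,w)$ reaches the halting state. Queue machines simulate Turing machines by cycling a binary code of the tape through the queue \cite{Min,SS}. Thus, for every recursively enumerable set $\CE\subset\IN$, there are a queue machine and a computable sequence of words $w_e$ such that the machine halts on $w_e$ if and only if $e\in\CE$.

By recording the parity of the time in the non-halting states, we may assume that $\sigma_\alpha\neq\tau_\alpha$ for all $\alpha$. By deleting inaccessible states, we may assume that each non-halting state other than $\sigma_0$ equals $\tau_\alpha$ for some $\alpha$.

\section{A subgroup of $F$ defined by ping-pong}
In this section we fix an integer $d\geq1$ and construct a group $K=K_d$ with three generators. Set $N:=6d+5$ and $m:=3d+1$.

We tile an interval $\Omega$ by half-open unit intervals $[k,k+1)$, $k\in\IZ$, which we call {\bf cells}. They are named
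$$
X_i\ \ (|i|\leq N+1),\qquad Y_i\ \ (|i|\leq N),\qquad C_j^{\pm}\ \ (0\leq j\leq d),\qquad E^\pm .
$$
For $|i|\leq N$ the cells $X_i$ and $Y_i$ are adjacent, and $W_i:=X_i\cup Y_i$. We also put $W_{\pm(N+1)}:=X_{\pm(N+1)}$. In the middle of $\Omega$ is $W_0$, with $X_0$ on the left. From there to the right end the order is
$$
W_0,\ C_0^+,\ E^+,\ W_1,\ldots,W_6,\ C_1^+,\ W_7,\ldots,W_{12},\ C_2^+,\ \ldots,\ C_d^+,\ W_{6d+1},\ldots,W_{N+1},
$$
so that $C_j^+$ lies between $W_{6j}$ and $W_{6j+1}$. Inside the intervals $W_i$ we require that
\begin{equation}\label{eq-order}
\text{the left cell of $W_i$ is $Y_i$ for $1\leq i<m$, and is $X_i$ for $m\leq i\leq N$.}
\end{equation}
The part to the left of $W_0$ is the mirror image of the part to its right, with all signs changed. We regard $X_0$ and $Y_0$ as their own mirror images. Put
$$
J:=E^-\cup C_0^-\cup W_0\cup C_0^+\cup E^+ .
$$

Write $(P,P')$ for the union of the cells strictly between $P$ and $P'$. We choose dyadic homeomorphisms $x,y,a$ of $\Omega$ as follows.
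\begin{itemize}
\item For odd $i$, the map $x$ sends $(X_{i-1},X_{i+1})$ onto $X_i$. For even $i$, it sends $X_i$ onto $(X_{i-1},X_{i+1})$. When $i=\pm(N+1)$, the latter interval is understood to extend to the end of $\Omega$.
\item The map $y$ satisfies the same conditions for the cells $Y_i$. When $i=\pm N$, the interval $(Y_{i-1},Y_{i+1})$ is understood to extend to the outer end of $Y_i$. On $X_{\pm(N+1)}$ the map $y$ is the identity.
\item The map $a$ sends $E^-$ onto $J\setminus E^+$ and $J\setminus E^-$ onto $E^+$. It is the identity outside $J$.
\end{itemize}
Each of the non-identity pieces matches one cell with a union of $k\geq2$ cells. We cut that cell into $k$ standard dyadic intervals and match them affinely with the $k$ cells. Then the map from the single cell to the larger interval has all its slopes at least $2$. In particular, $a$ has no fixed point in the interior of $J$. We set
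$$
K:=\langle x,y,a\rangle ,
$$
and we regard $K$ as a subgroup of $F$. Elements of $\Gamma$ act on $\Omega$ through $K$.

A \emph{letter} is one of $x^{\pm1},y^{\pm1},a^{\pm1}$. The supports of the letters are the intervals $\supp x^{\pm1}:=\Omega$, $\supp y^{\pm1}:=\Omega\setminus(X_{-N-1}\cup X_{N+1})$ and $\supp a^{\pm1}:=J$. The support of a conjugate $g\ell g^{-1}$ is $g\supp\ell$.

The {\bf feet} of $x$ are the $X_i$ with $i$ odd, and the feet of $x^{-1}$ are the $X_i$ with $i$ even. The feet of $y^{\pm1}$ are defined in the same way from the $Y_i$, and the foot of $a^{\pm1}$ is $E^\pm$. The remaining cells $C_j^\pm$ are called {\bf free}. If a cell $P\subset\supp\ell$ is not a foot of $\ell^{-1}$, then $\ell P$ is contained in a foot of $\ell$, which we denote by $\ell*P$.

A reduced word $\gamma=\ell_k\cdots\ell_1$ is {\bf admissible} at a free cell $C$ if $\ell_{i-1}\cdots\ell_1C\subset\supp\ell_i$ for all $i$. Its {\bf itinerary} is the sequence of cells $P_0=C$, $P_i=\ell_i*P_{i-1}$. Since $\gamma$ is reduced, this is well defined, and $\ell_i\cdots\ell_1C\subset P_i$. The first lemma is the ping-pong argument of \cite{BBKMZ}.

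\begin{lemma}\label{lem-ping}
Let $C$ be a free cell. The map $\gamma\mapsto\gamma C$ is a bijection from the words admissible at $C$ onto the set of $K$-translates of $C$, and distinct translates are disjoint. The stabilizer of $C$ is generated by the conjugates of letters whose supports are disjoint from $C$. In particular, it fixes $C$ pointwise.
\end{lemma}
\begin{proof}
Suppose that $\gamma,\gamma'$ are admissible and $\gamma C$ meets $\gamma'C$. Their itineraries end in the same cell, so either both words are empty or they have the same leftmost letter. By induction $\gamma=\gamma'$.

Now let $\gamma$ be admissible and let $\ell$ be a letter. Either $\gamma C$ is disjoint from $\supp\ell$, or it is contained in $\supp\ell$ and the reduced form of $\ell\gamma$ is admissible. Hence the Schreier graph of the orbit of $C$ is the tree of admissible words, with a loop labelled $\ell$ at $\gamma$ whenever $\gamma C\cap\supp\ell=\emptyset$. The corresponding elements $\gamma^{-1}\ell\gamma$ generate the stabilizer.
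\end{proof}

For $\ell\in\{x^{\pm1},y^{\pm1}\}$, the following rules can be read from the definitions.
\begin{enumerate}
\item[(R1)] The cell $\ell*C_j^+$ lies in $W_{6j+1}$ if $\ell$ is positive, and in $W_{6j}$ if $\ell$ is negative. Moreover, $\ell*E^\pm=\ell*C_0^\pm$.
\item[(R2)] Let $P$ be a cell of $W_i$, $1\leq i\leq N$, which is not a foot of $\ell^{-1}$. If $\ell$ has a foot in $W_i$, then $\ell*P$ is that foot. Otherwise $\ell*P$ lies in $W_{i+1}$ if $P$ is the right cell of $W_i$, and in $W_{i-1}$ if $P$ is the left cell.
\item[(R3)] On cells outside $W_0$, the operation $P\mapsto\ell*P$ commutes with taking mirror images.
\end{enumerate}
By (R2), an itinerary can pass from either cell of $W_i$ to the other one, and from the right cell to $W_{i+1}$. Therefore every foot to the right of $J$ is the end of an itinerary from $C_0^+$ that avoids $W_0$. The feet to the left of $J$ are reached from $C_0^-$ by symmetry, and those in $J$ are reached in one step. So every foot contains a translate of a free cell.

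We write $v:=C_0^+$. Let $V$ be the set of $K$-translates of $v$, and let $S$ be the stabilizer of $v$. The action of $K$ preserves the linear order of $V$, so a finite orbit of a subgroup of $K$ on $V$ is a single point.

\begin{lemma}\label{lem-fix}
The group $S$ fixes every free cell, and it fixes $wv$ for every $w\in\Gamma^+$. The action of $K$ on $V$ is faithful.
\end{lemma}
\begin{proof}
The supports of the letters are symmetric, and each of $a^{\pm1}$ has a single foot. By (R3) and induction on the length, the same words are admissible at $C_j^+$ and at $C_j^-$, and at every step the cells of the two itineraries are equal or mirror images. So the two Schreier graphs of Lemma \ref{lem-ping} are the same. Consequently, for any $g\in K$, the support of a conjugate of a letter either contains both of $gC_j^\pm$ or is disjoint from both.

Supports are intervals. Hence, if $v$ lies in the convex hull of $gC_j^-\cup gC_j^+$, a support that is disjoint from $v$ is disjoint from $gC_j^\pm$. In that case $S$ fixes $gC_j^\pm$ by Lemma \ref{lem-ping}. This applies to $g=1$ and any $j$. It also applies to $j=0$ and a non-empty positive word $g=w$, since $wC_0^\pm\subset W_{\pm1}$.

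If $g\in K$ acts trivially on $V$, then all its conjugates are in $S$, so $g$ fixes pointwise all the translates of free cells. It remains to see that their union is dense. A point $t$ outside this union lies in a foot of some letter $\ell_1$, the point $\ell_1^{-1}t$ lies in a foot of some letter $\ell_2$, and so on. Each $\ell^{-1}$ maps a foot of $\ell$ onto a union of cells, with slopes at least $2$. Thus, for every $k$, the point $t$ lies in a translate of a foot of length at most $2^{-k}$. This interval contains a translate of a free cell.
\end{proof}

Let $\CM\subset\Gamma$ be the set of reduced words in $x,y$ that are admissible at $v$ and whose itinerary avoids $W_0$. The last part of the next lemma is the reason for the choice \eqref{eq-order}.

\begin{lemma}\label{lem-M}
\begin{enumerate}
\item[(a)] If $\mu\in\CM$ and $r\in\Gamma^+$, then the concatenation $\mu r$ is reduced and belongs to $\CM$. In particular, $\Gamma^+\subset\CM$.
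\item[(b)] Every element of $V$ fixed by $S$ has the form $\mu a^kv$ with $\mu\in\CM$ and $k\in\IZ$.
\item[(c)] Every $\mu\in\CM$ is admissible at each of $C_0^+,\ldots,C_d^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (R1), the rightmost letter of a non-empty $\mu\in\CM$ is positive. It takes $v$ and both cells of $W_1$ into the same foot. After its first cell, the itinerary of $r$ stays in $W_1$, and the claim follows.

(b) Write the element as $\mu a^kv$, where $\mu a^k$ is admissible at $v$ and the rightmost letter of $\mu$ is not $a^{\pm1}$. We may assume that $\mu$ is not empty. The conjugate $\mu a\mu^{-1}$ moves $\mu a^kv$, so it is not in $S$. Hence its support $\mu J$ meets $v$.

Since $a^kv$ lies in one of $E^-,C_0^+,E^+$, rule (R1) shows that $\mu$ is admissible at $C_0^-$ or at $C_0^+$, and hence at both. After the first letter, the images of the end cells $E^\pm$ of $J$ follow the itineraries from $C_0^\pm$. Suppose that the itinerary from $C_0^+$ enters $W_0$. At that step both itineraries are in the same foot, so this foot contains the whole image of $J$. Then $\mu J$ is contained in a foot as well, which is impossible because it meets $v$. So the itinerary avoids $W_0$. The first occurrence of $a^{\pm1}$ in $\mu$ could only be applied in $W_0$, so there is none. Thus $\mu\in\CM$.

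(c) We first follow a non-empty $\mu$ from $C_0^+$ and from $C_d^+$ simultaneously. The first letter is positive and leads to $W_1$ and to $W_{6d+1}=W_{2m-1}$, respectively. Suppose that at some step we are at the feet of one and the same letter in $W_i$ and in $W_{2m-i}$, with $1\leq i<m$. Both feet lie in the supports of $x$ and $y$. By \eqref{eq-order}, one is a left cell and the other is a right cell. By (R2), the next letter either preserves both indices or changes them by one in opposite directions.

The first index never becomes $0$. So this situation persists until the word ends or both indices equal $m$. In the latter case the two itineraries coincide from then on. Hence $\mu$ is admissible at $C_d^+$. Finally, the other $C_j^+$ lie between $C_0^+$ and $C_d^+$, and supports are intervals, so $\mu$ is admissible at them too.
\end{proof}

For $1\leq h\leq N$, let $U_h$ be the convex hull of $W_{-h}\cup W_h$.

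\begin{lemma}\label{lem-ah}
For $1\leq h\leq N$ there is a conjugate $a_h$ of $a$ such that $a_hv\subset W_h$, and whose support lies in $U_h$ and contains every cell strictly between $W_{-h}$ and $W_h$.
\end{lemma}
\begin{proof}
Choose $\mu\in\CM$ whose itinerary ends in $W_h$, and put $a_h:=\mu a\mu^{-1}$. By (R1) and (R3) we have $\mu E^\pm\subset W_{\pm h}$, which gives the claim about the support $\mu J$. In particular $\mu^{-1}v\subset J\setminus E^-$, so $a_hv\subset\mu E^+\subset W_h$.
\end{proof}

\section{Queue machines and linear equations}
From now on we fix a queue machine. We express halting by a system of linear equations, and we show that a rather weak kind of solution already forces the machine to halt.

Let $I$ be the set of rules together with one more index $*$, and put $n:=|I|$. We set $\tau_*:=\sigma_0$ and $u_*:=1$, and leave $\sigma_*$ undefined. The standard basis rows are denoted by $e_\alpha$, $\alpha\in I$. For $w\in\Gamma^+$, consider the equations
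\begin{equation}\label{eq-system}
\lambda_jA\rho_j=c_j\qquad(1\leq j\leq d)
\end{equation}
in an unknown matrix $A=(A_{\alpha\beta})_{\alpha,\beta\in I}$, where the rows $\lambda_j$ and the columns $\rho_j$ over $\IZ\Gamma^+$ are as follows.
\begin{itemize}
\item The first equation is $A_{**}=w$. That is, $\lambda_1=e_*$, $\rho_1=e_*^{\top}$ and $c_1=w$.
\item For each pair $\alpha\neq\beta$ there is the equation $e_\alpha Ae_\beta^\top=0$.
\item For each non-halting state $\sigma$ there is an equation $\lambda A\rho=0$. The entries of $\lambda$ and $\rho$ in position $\alpha$ are $u_\alpha$ and $1$ if $\tau_\alpha=\sigma$, they are $-1$ and $r_\alpha$ if $\sigma_\alpha=\sigma$, and they are $0$ otherwise.
\end{itemize}
For a diagonal matrix $A$, the left-hand side of the equation of $\sigma$ is
\begin{equation}\label{eq-state}
\sum_{\tau_\alpha=\sigma}u_\alpha A_{\alpha\alpha}-\sum_{\sigma_\alpha=\sigma}A_{\alpha\alpha}r_\alpha .
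\end{equation}
Only $c_1$ depends on $w$, we have $c_j=0$ for $j>1$, and each $\rho_j$ has an entry equal to $1$. We use the number $d$ of equations to define $K=K_d$ and $\CM$.

\begin{proposition}\label{prop-eq}
If the machine halts on $w$, then \eqref{eq-system} has a diagonal solution over $\IZ\Gamma^+$. Conversely, suppose that $A$ has entries in the $\IQ$-span of $\CM$ and that
$$
(\lambda_jA\rho_j-c_j)(\gamma)\in2\IZ\qquad\text{for all $j$ and all $\gamma\in\CB$.}
$$
Then the machine halts on $w$.
\end{proposition}
\begin{proof}
Given a halting run, put $A_{**}:=w$, and let $A_{\alpha\alpha}$ be the sum of the words $\mu$ over all the steps \eqref{eq-step} of the run that use $\alpha$. Each non-halting configuration of the run contributes once to each sum in \eqref{eq-state}, so this is a solution.

For the converse, consider the directed graph on $Q\times\Gamma$ whose edges are given by \eqref{eq-step}, for all rules $\alpha$ and all $\mu\in\CM$. By Lemma \ref{lem-M}(a) the word $\mu r_\alpha$ is reduced. So at most one edge leaves any vertex, and the maximal directed path from $(\sigma_0,w)$ is the run of the machine.

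Let $\CO$ be the connected component of $(\sigma_0,w)$, ignoring directions. Since out-degrees are at most one, from every vertex of $\CO$ there is a directed path to a vertex of the run (compare \cite{Post}). If $u_\alpha\mu\in\CB$, then $\mu r_\alpha\in\CB$, and therefore $\CO\subset Q\times\CB$. Suppose that the machine does not halt on $w$. No edge leaves a vertex with the halting state, so $\CO$ contains no such vertex.

If $\mu\in\CM$, $u,r\in\Gamma^+$ and $u\mu r\in\CB$, then the reduced word $\mu r$ is in $\CB$, and hence so is $\mu$. By hypothesis, the off-diagonal entries of $A$ have even coefficients on $\CB$. So they contribute even integers to the coefficients on $\CB$ in the equation of a state. It follows that the coefficient of $\gamma$ in \eqref{eq-state} is an even integer for every $(\sigma,\gamma)\in\CO$.

We add these coefficients over $\CO$; only finitely many are non-zero. For a rule $\alpha$ and $\mu\in\CM$, the number $A_{\alpha\alpha}(\mu)$ occurs with a plus sign if the head of the edge \eqref{eq-step} is in $\CO$, and with a minus sign if its tail is. These terms cancel, and we are left with
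$$
\sum_{(\sigma_0,\gamma)\in\CO}A_{**}(\gamma)\in2\IZ .
$$
But by the first equation, the term with $\gamma=w$ is odd and all the others are even. This is a contradiction.
\end{proof}

\section{A splitting problem for $K$-modules}
We now encode the system \eqref{eq-system} in a finitely generated submodule of a permutation module.

By Lemma \ref{lem-fix}, the formula $(gv)\cdot w:=gwv$ defines a right action of $\Gamma^+$ on $V$ that commutes with $K$. So $\IZ V$ and $\IQ V$ are left $K$-modules and right $\IZ\Gamma^+$-modules. Let $V_j$ be the set of $K$-translates of $C_j^+$. By the same lemma there are $K$-homomorphisms
$$
\pi_j\colon\IQ V\to\IQ V_j,\qquad gv\mapsto gC_j^+ .
$$
For $1\leq j\leq d$ we put
$$
\delta_j:=a_{6j+3}v-v,\qquad\varepsilon_j:=a_{6j+5}v-v .
$$

\begin{lemma}\label{lem-layers}
Let $1\leq j\leq d$.
\begin{enumerate}
\item[(a)] The set $\delta_j\,\IZ\Gamma^+$ is contained in the $K$-submodule of $\IZ V$ generated by $\varepsilon_j$.
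\item[(b)] If $i<j$, then $\pi_j$ vanishes on $\delta_i\,\IZ\Gamma^+$ and on $\varepsilon_i\,\IZ\Gamma^+$.
\item[(c)] Let $p\in\IQ\Gamma$ be a linear combination of elements $u\mu$ with $u\in\Gamma^+$ and $\mu\in\CM$. If $(a_{6j+3}-1)\,p\,C_j^+\in2\IZ V_j$, then $p(\gamma)\in2\IZ$ for all $\gamma\in\CB$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both $x^{-1}$ and $y^{-1}$ map each of $W_{\pm(6j+4)}$ into itself, and hence map $U_{6j+4}$ into itself. So for $w\in\Gamma^+$ the element $g:=w^{-1}a_{6j+3}w$ is supported in $U_{6j+4}$. It therefore fixes $a_{6j+5}v\subset W_{6j+5}$, and
$$
\delta_j\cdot w=(a_{6j+3}-1)wv=w(g-1)v=-w(g-1)\varepsilon_j .
$$

(b) For $w\in\Gamma^+$ we have $wC_j^+\subset C_j^+\cup W_{6j+1}$. This set is disjoint from $U_{6i+5}$, so $a_{6i+3}$ and $a_{6i+5}$ fix $wC_j^+$.

(c) By (R1) and (R2), any $\gamma\in\CB$ is admissible at $C_j^+$, and its itinerary stays in $W_{6j}\cup C_j^+\cup W_{6j+1}\cup W_{6j+2}$. So $\gamma C_j^+$ lies in the interior of the support of $a_{6j+3}$, and its orbit under this element is infinite. The coefficients of $p\,C_j^+$ along this orbit are congruent modulo $2\IZ$, and almost all of them are zero. Hence the coefficient of $\gamma C_j^+$ is in $2\IZ$.

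We claim that this coefficient is $p(\gamma)$. If $u\mu C_j^+=\gamma C_j^+$, then $\mu C_j^+=u^{-1}\gamma C_j^+$. The word $\mu$ is admissible at $C_j^+$ by Lemma \ref{lem-M}(c), and so is $u^{-1}\gamma\in\CB$. By Lemma \ref{lem-ping} we get $u\mu=\gamma$ in $\Gamma$, as required.
\end{proof}

Let $L:=(\IZ V)^n$, with elements written as rows indexed by $I$. Matrices over $\IZ\Gamma^+$ act on $L$ from the right by $K$-endomorphisms. For $t\in\IZ V$ and a row $\xi$ over $\IZ\Gamma^+$, we have $t\xi\in L$.

For each $j$ choose $\beta$ with $(\rho_j)_\beta=1$, and put $\Xi_j:=\{e_\alpha-(\rho_j)_\alpha e_\beta\;|\;\alpha\in I\}$. This finite set generates the left $\IZ\Gamma^+$-module of rows $\xi$ with $\xi\rho_j=0$. Let $L_0\leq L$ be the $K$-submodule generated by
$$
2^{d+1}ve_\alpha\quad(\alpha\in I),\qquad 2^j\varepsilon_j\xi\quad(1\leq j\leq d,\ \xi\in\Xi_j).
$$
Put $f_j:=2^j\delta_j\lambda_j\in L$. For $w\in\Gamma^+\cup\{0\}$, with $c_1=w$ and $c_j=0$ for $j>1$, let $M_w\leq L\oplus L$ be the $K$-submodule generated by $0\oplus L_0$ and the elements
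$$
(2^{d+1}ve_\alpha,0)\quad(\alpha\in I),\qquad b_j(w):=(f_j,\,2^j\delta_jc_je_*)\quad(1\leq j\leq d).
$$
It is finitely generated and contains $2^{d+1}(L\oplus L)$. Its projection $L_1$ to the first summand does not depend on $w$, and $M_0=L_1\oplus L_0$. For any submodule $M\leq L\oplus L$ we write
$$
T(M):=M\cap(0\oplus L).
$$

For a given $w\in\Gamma^+$, define $K$-homomorphisms $\Theta_j\colon L\oplus L\to\IZ V_j$ by
$$
\Theta_j(f,f'):=\pi_j(f'\rho_j-f_*c_j),
$$
where $f_*$ is the entry of $f$ in position $*$. Then
\begin{equation}\label{eq-theta}
\Theta_j(M_w)\subset2^{j+1}\IZ V_j .
\end{equation}
Indeed, $\Theta_j$ kills the generators of index less than $j$ by Lemma \ref{lem-layers}(b). It kills $b_j(w)$ by the definition of $c_j$, $\lambda_1$ and $\rho_1$. It kills $(0,2^j\varepsilon_j\xi)$ because $\xi\rho_j=0$. All the other generators are divisible by $2^{j+1}$.

\begin{lemma}\label{lem-graph}
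Let $w\in\Gamma^+$. Suppose that there is a $K$-homomorphism $\varphi\colon L_1\to L$ with $\Theta_j(f_j,\varphi(f_j))\in2^{j+1}\IZ V_j$ for all $j$. Then the machine halts on $w$.
\end{lemma}
\begin{proof}
Since $L_1\supset2^{d+1}L$, the map $\varphi$ extends to a $K$-endomorphism of $(\IQ V)^n$. Each entry of $\varphi(ve_\alpha)$ is fixed by $S$ and has finite support, so $S$ fixes every element of this support. By Lemma \ref{lem-M}(b),
$$
\varphi(ve_\alpha)=\sum_\beta\widetilde A_{\alpha\beta}\,v\,e_\beta ,
$$
where $\widetilde A_{\alpha\beta}$ is a rational linear combination of words $\mu a^k$ with $\mu\in\CM$. Let $A$ be the matrix over $\IQ\Gamma$ obtained by deleting the factors $a^k$.

We have $f_j=2^j(a_{6j+3}-1)\sum_\alpha(\lambda_j)_\alpha ve_\alpha$, where the entries of $\lambda_j$ now act from the left. By equivariance,
$$
\varphi(f_j)\rho_j=2^j(a_{6j+3}-1)\,\lambda_j\widetilde A\rho_j\,v .
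$$
Since $j\geq1$, the element $a$ fixes $rC_j^+$ for every $r\in\Gamma^+$. So after applying $\pi_j$ we may replace $\widetilde A$ by $A$, and we obtain
$$
\Theta_j(f_j,\varphi(f_j))=2^j(a_{6j+3}-1)(\lambda_jA\rho_j-c_j)\,C_j^+ .
$$
By Lemma \ref{lem-M}(a), we can apply Lemma \ref{lem-layers}(c) to $p=\lambda_jA\rho_j-c_j$. Hence $A$ satisfies the hypothesis of the second part of Proposition \ref{prop-eq}.
\end{proof}

For a matrix $A$ over $\IZ\Gamma^+$, let $\Phi_A$ be the automorphism $(f,f')\mapsto(f,f'+fA)$ of the $K$-module $L\oplus L$.

\begin{proposition}\label{prop-split}
Let $w\in\Gamma^+$.
\begin{enumerate}
\item[(a)] If $A$ is a solution of \eqref{eq-system} over $\IZ\Gamma^+$, then $\Phi_A(M_0)=M_w$.
\item[(b)] If $T(M_w)$ is a direct summand of the $K$-module $M_w$, then the machine halts on $w$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The map $\Phi_A$ fixes $0\oplus L_0$ pointwise, and it changes $(2^{d+1}ve_\alpha,0)$ by an element of $0\oplus L_0$. Moreover,
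$$
\Phi_A(b_j(0))-b_j(w)=(0,2^j\delta_j\xi),\qquad\text{where }\xi:=\lambda_jA-c_je_* .
$$
As $\xi\rho_j=0$, the row $\xi$ is a left $\IZ\Gamma^+$-combination of elements of $\Xi_j$. By Lemma \ref{lem-layers}(a), $2^j\delta_j\xi\in L_0$. Thus, modulo $0\oplus L_0$, the generators of $M_0$ are sent to those of $M_w$.

(b) A complement of $T(M_w)$ in $M_w$ is the graph of a $K$-homomorphism $L_1\to L$. Now apply \eqref{eq-theta} and Lemma \ref{lem-graph}.
\end{proof}

\section{The isomorphism problem for subgroups of $F$}
Our next task is to build a subgroup of $F$ whose isomorphism type remembers a module $M$ together with $T(M)$. To tell the two copies of $L$ apart, we let an additional group act on a cover of the first one.

The group $\widetilde K:=\IZ\wr_VK$ acts faithfully on $\widetilde V:=V\times\IZ$. Let $\widetilde L:=(\IZ\widetilde V)^n$, and let $\eta\colon\widetilde L\to L$ be induced by the projection $\widetilde V\to V$. We let $\widetilde K$ act on $L$ through $K$. Then
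\begin{equation}\label{eq-wreath}
(\widetilde L\oplus L)\rtimes\widetilde K=\big((\IZ^n\wr\IZ)\times\IZ^n\big)\wr_VK .
\end{equation}
This group embeds in $F$. Indeed, realize $(\IZ^n\wr\IZ)\times\IZ^n$ by dyadic homeomorphisms supported in $v$. By Lemmas \ref{lem-ping} and \ref{lem-fix}, the translates of $v$ are disjoint, $S$ fixes $v$ pointwise, and $K$ is faithful on $V$. So these homeomorphisms and $K$ generate the wreath product \eqref{eq-wreath}. We fix this embedding.

Let $M$ be a finitely generated $K$-module with $2^{d+1}(L\oplus L)\leq M\leq L\oplus L$. We define
$$
B(M):=\{(f,f')\in\widetilde L\oplus L\;|\;(\eta f,f')\in M\},\qquad G(M):=B(M)\rtimes\widetilde K\leq F .
$$
The $\widetilde K$-module $\ker\eta$ is generated by the $n$ elements $((v,1)-(v,0))e_\alpha$. Together with four generators of $\widetilde K$ and lifts of the generators of $M$, they generate $G(M)$. In particular, a finite generating set of $G(M_w)$ can be computed from $w$.

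\begin{lemma}\label{lem-recover}
Let $G=G(M)$ and $B=B(M)$.
\begin{enumerate}
\item[(a)] Every isomorphism $G(M)\to G(M^\sharp)$ maps $B(M)$ onto $B(M^\sharp)$. It induces an automorphism $\theta$ of $K$ and an additive isomorphism $\psi\colon M\to M^\sharp$ with $\psi(gb)=\theta(g)\psi(b)$ and $\psi(T(M))=T(M^\sharp)$.
\item[(b)] The centralizer of $B\cap G'$ in $G$ is $B$, and the centralizer of $G'$ in $G$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We describe all the objects involved in terms of the abstract group $G$. A non-trivial element of $K$ has an infinite orbit on $V$, and so a non-trivial element of $\widetilde K$ has an infinite orbit on $\widetilde V$. If $g$ belongs to an abelian normal subgroup of $G$, then $(g-1)^2B=0$. Since $B\supset2^{d+1}\widetilde L$, the element $g$ has no infinite orbit on $\widetilde V$, and hence $g\in B$. Thus $B$ is the largest abelian normal subgroup of $G$. In the same way, $\IZ^{(V)}$ is the largest abelian normal subgroup of $G/B=\widetilde K$.

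Let $R:=B\rtimes\IZ^{(V)}$ be its preimage in $G$, so that $G/R=K$. The centre of $R$ consists of the elements of $B$ fixed by $\IZ^{(V)}$. These are the elements with first coordinate zero, and their image in $M$ is $T(M)$. Finally, $2^{d+1}\ker\eta\leq R'\leq\ker\eta$ and $M$ is torsion-free. So $M=B/\ker\eta$ is the quotient of $B/R'$ by its torsion subgroup.

(b) The group $B\cap G'$ contains $2^{d+1}\ker\eta$, on which $\widetilde K$ acts faithfully. This gives the first claim. The group $K$ is not abelian, because $x$ does not preserve the support of $a$. As $K$ is transitive and faithful on $V$, the normal subgroup $K'$ has no fixed point there, and so it has no finite orbit. Hence no non-zero element of $B$ commutes with $K'$.
\end{proof}

\begin{theorem}\label{thm-iso}
For $w\in\Gamma^+$, the groups $G(M_w)$ and $G(M_0)$ are isomorphic if and only if the machine halts on $w$. In particular, the isomorphism problem for finitely generated subgroups of $F$ is unsolvable.
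\end{theorem}
\begin{proof}
Suppose that the machine halts, and let $A$ be the solution given by Proposition \ref{prop-eq}. The automorphism
\begin{equation}\label{eq-lift}
(f,f')\mapsto(f,f'+(\eta f)A)
\end{equation}
of $\widetilde L\oplus L$ commutes with $\widetilde K$. By Proposition \ref{prop-split}(a) it maps $B(M_0)$ onto $B(M_w)$, so the two groups are isomorphic.

Conversely, $T(M_0)=0\oplus L_0$ is a direct summand of $M_0$. If the groups are isomorphic, then $T(M_w)$ is a direct summand of $M_w$ by Lemma \ref{lem-recover}(a), and the machine halts by Proposition \ref{prop-split}(b). For the last claim, take a machine with unsolvable halting problem.
\end{proof}

A small change in the module gives the analogous result for automorphisms.

\begin{theorem}\label{thm-aut}
There are a finitely generated subgroup $G\leq F$ and an element $g\in G$ whose orbit under $\operatorname{Aut}(G)$ is not a recursive subset of $G$.
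\end{theorem}
\begin{proof}
Take a machine with unsolvable halting problem. Let $M$ be generated by $M_0$ and $(0,2\varepsilon_1e_*)$, and put $G:=G(M)$. By Lemma \ref{lem-layers}(a), replacing $M_0$ by any $M_w$ gives the same module $M$. Fix $\widetilde f\in\widetilde L$ with $\eta\widetilde f=f_1$, and consider the elements
$$
g:=(\widetilde f,0),\qquad g_w:=(\widetilde f,2\delta_1we_*)
$$
of $B(M)$. They lift $b_1(0)$ and $b_1(w)$. Since $F$ has solvable word problem, a word for $g_w$ in the generators of $G$ can be found by search. We show that $g_w$ is in the orbit of $g$ exactly when the machine halts on $w$.

If it halts, the diagonal solution $A$ satisfies $e_*A=we_*$. So \eqref{eq-lift} defines an automorphism of $G$ taking $g$ to $g_w$.

Conversely, suppose that some automorphism takes $g$ to $g_w$. The submodule $L_1\oplus0$ is a complement of $T(M)$ in $M$, and it contains $b_1(0)$. By Lemma \ref{lem-recover}(a), there is a complement containing $b_1(w)$. It is the graph of a $K$-homomorphism $\varphi\colon L_1\to L$, and $\Theta_1(f_1,\varphi(f_1))=\Theta_1(b_1(w))=0$. For $j>1$ the map $\Theta_j$ kills $(0,2\varepsilon_1e_*)$ by Lemma \ref{lem-layers}(b), so $\Theta_j(M)\subset2^{j+1}\IZ V_j$ by \eqref{eq-theta}. The machine halts by Lemma \ref{lem-graph}.
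\end{proof}

\section{On subgroups with two generators}
To reduce the number of generators in Theorem \ref{thm-iso}, we need an embedding into a two-generated group that does not depend on the choice of a generating set. For a group $H$, let $\Delta(H)\leq H^{(D)}$ consist of the functions whose values have trivial product in $H/H'$, and put
$$
\widehat H:=\Delta(H)\rtimes F\leq H\wr_DF .
$$
The isomorphism type of $\widehat H$ depends only on that of $H$.

\begin{lemma}\label{lem-two}
Let $h_1,\ldots,h_k$ generate $H$, with $h_1\cdots h_k=1$. Let $f\in\Delta(H)$ take the value $h_i$ at $2^{-i-1}$ and be trivial elsewhere. Then $\widehat H$ is generated by $s_0$ and $fs_1$.
\end{lemma}
\begin{proof}
Let $P:=\langle s_0,fs_1\rangle$, which projects onto $F$, and let $P_0:=P\cap\Delta(H)$. We must show that $P_0=\Delta(H)$.

For $t\in D$, evaluation at $t$ is a homomorphism from the stabilizer $P_t$ to $H$. For $t=1/4$ it sends $s_0^{1-i}(fs_1)s_0^{i-1}$ to $h_i$, so it is onto. By transitivity it is onto for all $t$. Hence the values of the elements of $P_0$ at $t$ form a normal subgroup $H_0$ of $H$, which does not depend on $t$.

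We first show that $H_0=H$. Choose a dyadic $t<1/2$ in $D$ with $f(t)=1$, and choose $g\in F$ supported in $[0,1/2]$ with $g^{-1}t=2^{-i-1}$. Let $f'g\in P$ be a lift of $g$. As $g$ commutes with $s_1$, the products $(f'g)(fs_1)$ and $(fs_1)(f'g)$ agree modulo $P_0$. Comparing their values at $t$ gives $f'(t)h_i\equiv f'(t)$ modulo $H_0$. So $h_i\in H_0$ for all $i$.

Next fix any $t\in D$, and choose finitely many elements of $P_0$ whose values at $t$ generate $H$. Given $f'\in P_0$, we can conjugate them all by one element of $P_t$ so that their supports meet that of $f'$ at most in $t$. Their values at $t$ still generate $H$, and their commutators with $f'$ are supported in $\{t\}$. So $f'(t)$ is central modulo the normal subgroup of $H$ formed by the values of the elements of $P_0$ supported in $\{t\}$. Since $f'(t)$ is arbitrary, $P_0$ contains $(H')^{(D)}$.

Finally, the image of $P_0$ in $(H/H')^{(D)}$ is an $F$-submodule, which we write additively. Given $h\in H/H'$, take $f'$ in this submodule with $f'(t)=h$. Take $g\in F$ that moves $t$ to the right and fixes the rest of the support of $f'$. Then $gf'-f'$ has the value $-h$ at $t$ and the value $h$ at $gt$, and it vanishes elsewhere. As $F$ is transitive on increasing pairs, we obtain all the functions with sum zero.
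\end{proof}

\begin{lemma}\label{lem-hat}
Let $G_1$ and $G_2$ be groups of the form $G(M)$. If $\widehat{G_1\times F}$ and $\widehat{G_2\times F}$ are isomorphic, then so are $G_1$ and $G_2$.
\end{lemma}
\begin{proof}
Let $G=G(M)$ and $B=B(M)$. We recover $G$ from the abstract group
$$
\Pi:=\widehat{G\times F}=(\Delta(G)\times\Delta(F))\rtimes F .
$$
The subgroup $\Sigma:=(F')^{(D)}$ is a non-abelian minimal normal subgroup of $\Pi$, and its centralizer is $\Delta(G)$. Any other non-abelian minimal normal subgroup would centralize both $\Sigma$ and the abelian normal subgroup $(B\cap G')^{(D)}$. By Lemma \ref{lem-recover}(b) it would lie in the abelian group $B^{(D)}$, which is absurd. So $\Sigma$ and $\Delta(G)$ are determined by $\Pi$.

The minimal normal subgroups of $\Sigma$ are its factors, one for each $t\in D$. Choose one of them. Its normalizer in $\Pi$ is the stabilizer $\Pi_t$. Conjugation by $\Delta(G)$ preserves supports, whereas the only non-empty finite subset of $D$ invariant under $\Pi_t$ is $\{t\}$. Also, evaluation at $t$ maps $\Delta(G)$ onto $G$. Therefore an element of $\Delta(G)$ has the same conjugacy class under $\Pi_t$ as under $\Delta(G)$ if and only if it is supported in $\{t\}$.

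These elements form the copy of $G'$ at $t$. By Lemma \ref{lem-recover}(b), its centralizer in $\Delta(G)$ is the kernel of evaluation at $t$. The quotient of $\Delta(G)$ by this centralizer is $G$.
\end{proof}

\begin{theorem}\label{thm-two}
For every recursively enumerable set $\CE\subset\IN$ there are elements $f,g\in F$ and a computable sequence $(g_e)_{e\in\IN}$ in $F$ such that
$$
\langle f,g_e\rangle\cong\langle f,g\rangle\quad\Longleftrightarrow\quad e\in\CE .
$$
\end{theorem}
\begin{proof}
The subgroup $\iota(F)\leq F_3$ permutes the gaps of the middle-thirds Cantor set and is affine on each of them. The Cantor function identifies this action with the action of $F$ on $D$. So $\iota(F)$ and a rescaled copy of $\iota(F)$ supported in $[1/3,2/3]$ generate $F\wr_DF$ inside $F_3$. Since $F_3$ and $F\times F$ embed in $F$, we can fix an embedding of the finitely generated group $(F\times F)\wr_DF$ in $F$.

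Take a queue machine and words $w_e$ for $\CE$ as in Section 1. For $w\in\Gamma^+\cup\{0\}$, put $H_w:=G(M_w)\times F\leq F\times F$. We can compute generators of $H_w$ from $w$, and we append the inverse of their product to the list. By Lemma \ref{lem-two}, the image of $\widehat{H_w}$ in $F$ is generated by the image $f$ of $s_0$ and one more element, computable from $w$. Call this element $g$ for $w=0$, and $g_e$ for $w=w_e$.

By Lemma \ref{lem-hat}, we have $\widehat{H_w}\cong\widehat{H_0}$ if and only if $G(M_w)\cong G(M_0)$. The result now follows from Theorem \ref{thm-iso}.
\end{proof}

\begin{corollary}
Let $G$ be a finitely generated group containing a copy of $F$, for instance $F_k$ with $k\geq2$, $\vec F$ or $\vec F_3$. There are $f,g\in G$ such that no algorithm decides, given $h\in G$, whether $\langle f,h\rangle\cong\langle f,g\rangle$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm-two} to a non-recursive set $\CE$, and use a fixed embedding $F\to G$. Adding $k-2$ middle edges to each caret embeds $F$ in $F_k$. The groups $\vec F$ and $\vec F_3$ are finitely generated and contain $F_3$, by \cite{GS} and \cite[Theorem 2]{AN}.
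\end{proof}

Our construction relies on submodules of wreath products. It gives no information on the following two questions.

\begin{problem}
Is the isomorphism problem solvable for finitely presented subgroups of $F$? Is it solvable for finitely generated maximal subgroups, which are finitely presented by \cite{Go4}?
\end{problem}

\begin{problem}
Is the isomorphism problem solvable for finitely generated solvable subgroups of $F$?
\end{problem}

\end{document}
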